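\documentclass[11pt]{article}
\usepackage[margin=1.15in]{geometry}
\usepackage{amssymb,amsmath,amsthm,enumerate,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\ud}{\mathrm d}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title{A sharp Harnack inequality and compactness for higher order critical equations without sign conditions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $2\le\sigma<n/2$ be an integer. We prove that every nonnegative solution of $(-\Delta)^\sigma u=u^{\frac{n+2\sigma}{n-2\sigma}}$ in $B_3\subset\R^n$ satisfies
$\sup_{B_1}u\cdot(\inf_{B_2}u)^{\frac{n-2\sigma+2}{2}}\le C(n,\sigma)$, and that the exponent is optimal. Nothing is assumed about the signs of the intermediate Laplacians or about the energy. When a positive potential is added, local compactness holds for all such potentials if and only if $n\ge6\sigma-1$. For potentials with non-degenerate zeros the threshold is $6\sigma+3$. We also show that limits of nonnegative solutions solve a polyharmonic obstacle problem, and that they need not solve the equation.
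\end{abstract}

\noindent{\bf Key words:} Higher order equations, Harnack inequality, Compactness, Obstacle problem.

\noindent{\bf Mathematics Subject Classification (2020)}\quad 35B44, 35B45, 35J30, 35J61

\section{Introduction}

We are concerned with a priori estimates for nonnegative solutions $u\in C^{2\sigma}(B_3)$ of
\begin{equation}\label{eq}
(-\Delta)^\sigma u-a(x)u=u^{\frac{n+2\sigma}{n-2\sigma}}\quad\text{in }B_3\subset\R^n,
\end{equation}
where $2\le\sigma<n/2$ is an integer and $a\ge0$. No boundary condition is imposed. The model case is
\begin{equation}\label{model}
(-\Delta)^\sigma u=u^{\frac{n+2\sigma}{n-2\sigma}},
\end{equation}
whose positive solutions define conformally flat metrics of constant $Q$-curvature of order $2\sigma$.

For the second order analogue of \eqref{model}, the basic local estimates are Schoen's Harnack inequality and energy bound \cite{S} (see Li--Zhang \cite{LZ} for a proof and extensions):
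\begin{equation}\label{schoen}
\sup_{B_1}u\cdot\inf_{B_2}u\le C,\qquad\int_{B_1}u^{\frac{2n}{n-2\sigma}}\le C .
\end{equation}
For $\sigma\ge2$ there is no maximum principle, and the local theory has been developed under the sign conditions
\begin{equation}\label{sign}
(-\Delta)^ju\ge0,\qquad j=1,\dots,\sigma-1,
\end{equation}
which entire solutions of \eqref{model} satisfy automatically \cite{Lin,WX}. Under \eqref{sign}, Jin--Xiong \cite{JX} extended the theorem of Caffarelli--Gidas--Spruck \cite{CGS} on isolated singularities. They also proved the first inequality in \eqref{schoen} for integral equations with a positive remainder, with a constant depending on that remainder. Following Niu--Peng--Xiong \cite{NPX} and Jin--Li--Xiong \cite{JLX}, Niu--Tang--Zhou \cite{NTZ} proved that the solutions of \eqref{eq} which satisfy \eqref{sign} are locally bounded if $a>0$ and $n\ge4\sigma$, or if $\Delta a>0$ on $\{a=0\}$ and $n\ge4\sigma+2$.

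The compactness theorems for $Q$-curvature on closed manifolds \cite{LX,MP,GKW} similarly rest on positivity hypotheses for the operator or its Green function. Carletti--Premoselli \cite{CP} need no such hypotheses for the Dirichlet problem when $n>6\sigma$, but they assume a bound on the energy, as Devillanova--Solimini \cite{DS} did for $\sigma=1$.

Huang--Li--Yang \cite{HLY} asked whether \eqref{sign} can be removed, and showed that for a range of subcritical exponents it holds near every non-removable singularity. Wei--Yang--Yang \cite{WYY} recently proved that this is false for \eqref{model} with $\sigma=2$; see also Huang--Li--Pu \cite{HLP}. Thus \eqref{sign} is a real restriction, and one would like to know which estimates hold for all nonnegative solutions. Our first result gives the correct form of the Harnack inequality.

\begin{theorem}\label{T1}
Every nonnegative solution of \eqref{model} in $B_3$ satisfies
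\begin{equation}\label{harnack}
\sup_{B_1}u\cdot\Big(\inf_{B_2}u\Big)^{\frac{n-2\sigma+2}{2}}\le C(n,\sigma).
\end{equation}
The exponent is optimal: there are positive solutions $u_i$ with $\inf_{B_2}u_i\to0$ for which the left side of \eqref{harnack} stays bounded away from zero. If $\Delta u\le0$ in $B_3$, then \eqref{schoen} holds with $C=C(n,\sigma)$.
\end{theorem}

We turn to potentials. We assume that $a\ge0$ and $\|a\|_{C^3(B_3)}\le A$, together with one of the conditions
\[
(\mathrm A_0)\quad a\ge1/A\ \text{ in }B_3,\qquad\qquad(\mathrm A_2)\quad\max\{a,\Delta a\}\ge1/A\ \text{ in }B_3 .
\]
On compact sets these are quantitative forms of the two hypotheses of \cite{NTZ}.

\begin{theorem}\label{T2}
Let $k\in\{0,2\}$, let $a$ satisfy $(\mathrm A_k)$, and let $u$ be a nonnegative solution of \eqref{eq}. Suppose that either
\begin{enumerate}[(i)]
\item $n\ge6\sigma+2k-1$, or
\item $n\ge4\sigma+k$ and $\Delta u\le0$ in $B_3$.
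\end{enumerate}
Then $\|u\|_{C^{2\sigma}(B_1)}\le C(n,\sigma,A)$.

The range in (i) is optimal. If $n\le6\sigma+2k-2$, there is $\alpha>0$ such that \eqref{eq} with $a=\alpha|x|^k$ has positive solutions $u_i$ with $u_i(0)\to\infty$.
\end{theorem}

Hence the sign conditions can be dropped from the compactness theorem of \cite{NTZ} exactly when $n\ge6\sigma-1$ in its first case, and exactly when $n\ge6\sigma+3$ in its second. In the remaining dimensions only the first of them is needed. In contrast with \cite{WYY}, the potential also restores \eqref{sign} at isolated singularities.

\begin{corollary}\label{C3}
Let $a$ satisfy $(\mathrm A_k)$, let $n\ge6\sigma+2k-1$, and let $u$ be a positive solution of \eqref{eq} in $B_3\setminus\{0\}$. Then either the singularity is removable, or \eqref{sign} holds in a punctured neighborhood of $0$.
\end{corollary}

Inequality \eqref{harnack} also tells us how compactness can fail for the model equation.

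\begin{theorem}\label{T4}
Let $u_i$ be nonnegative solutions of \eqref{model} in an open set $\Omega$. Along a subsequence, $u_i\to u$ in $L^1_{loc}(\Omega)$, where $u\ge0$ is lower semicontinuous, and $u_i\to u$ in $C^{2\sigma}_{loc}(\{u>0\})$. Moreover, for a Radon measure $\mu$,
\begin{equation}\label{obstacle}
(-\Delta)^\sigma u=u^{\frac{n+2\sigma}{n-2\sigma}}+\mu,\qquad\mu\ge0,\qquad\operatorname{supp}\mu\subset\{u=0\}.
\end{equation}
\end{theorem}

So blow up occurs only on the zero set of the limit, and \eqref{obstacle} is a semilinear version of the polyharmonic obstacle problem (see \cite{CF} for the biharmonic case). For $\sigma=1$ the strong maximum principle forces $\mu=0$. This is no longer so in higher order.

\begin{theorem}\label{T5}
Let $P=\R^4\times\{0\}\subset\R^n$. There are positive solutions $u_i$ of \eqref{model} in $B_3$ whose set of blow up points is $P\cap B_3$, and $\int_{B_1}u_i^{2n/(n-2\sigma)}\to\infty$. If $n=2\sigma+1$, the measure $\mu$ in \eqref{obstacle} is a positive multiple of the four-dimensional Hausdorff measure on $P$.
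\end{theorem}

For instance, positive solutions of $\Delta^2u=u^9$ in $\R^5$ can blow up along a hyperplane and converge to a function which is not a distributional solution. We do not know whether $\mu\ne0$ occurs for every $n>2\sigma$, nor whether every solution of \eqref{obstacle} is such a limit.

The proofs start from the universal one-sided bound $\Delta u\le C$. A bubble of scale $\lambda$ has the tail $\lambda^{(n-2\sigma)/2}|x|^{2\sigma-n}$, which dominates $|x|^2$ up to the radius $\rho=\lambda^{\frac{n-2\sigma}{2(n-2\sigma+2)}}$. Below this radius $u$ is almost superharmonic, and we show that it stays close to the bubble. At this radius the polyharmonic function $|x|^2$ can take over, and in our examples it does. The use of a Pohozaev identity at the first radius where a solution leaves a bubble goes back to Schoen \cite{S}, Li \cite{Li95} and Druet \cite{D}. The examples consist of bubbles at which the regular part of the solution nearly vanishes; a related mechanism is used in \cite{WYY}.

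Section 2 collects integral representations and a Pohozaev identity. Section 3 contains the blow up analysis, and Section 4 the examples. The main theorems are proved in Section 5.

\section{Integral representations and a Pohozaev identity}

Throughout the paper,
\[
s=n-2\sigma,\qquad\nu=\frac s2,\qquad p=\frac{n+2\sigma}{n-2\sigma},\qquad f=au+u^p .
\]
Thus $\nu(p-1)=2\sigma$ and $\nu(p+1)=n$. Let $G(x)=c_G|x|^{-s}$ be the fundamental solution of $(-\Delta)^\sigma$. For $1\le j\le\sigma-1$, $(-\Delta)^jG$ is a positive multiple of $|x|^{-s-2j}$. Let
\[
U(y)=\kappa(1+|y|^2)^{-\nu},\qquad U_\lambda(x)=\lambda^{-\nu}U(x/\lambda),\qquad m_0=\int_{\R^n}U^p,
\]
with $\kappa$ chosen so that $U=G*U^p$. Then $m_0G=\kappa|x|^{-s}$ and $\int U_\lambda^p=m_0\lambda^\nu$. Every positive solution of \eqref{model} in $\R^n$ is a translate of some $U_\lambda$ \cite{Lin,WX}.

We shall often use the following consequence of the interior $L^q$ theory. If $|(-\Delta)^\sigma v|\le K|v|+K'$ in $B_1$, then
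\begin{equation}\label{interior}
\|v\|_{C^3(B_{1/2})}\le C(n,\sigma,K)\big(\|v\|_{L^1(B_1)}+K'\big).
\end{equation}

\begin{lemma}\label{universal}
Every nonnegative solution of \eqref{eq} with $a\ge0$ satisfies $\int_{B_{5/2}}(u+f)\le C$ and $\Delta u\le C$ in $B_2$, where $C=C(n,\sigma)$.
\end{lemma}

\begin{proof}
Let $\eta\in C_c^\infty(B_3)$, $0\le\eta\le1$, equal $1$ on $B_{5/2}$, and let $q$ be a large integer. Then
\[
\int f\eta^q\le C\int u\eta^{q-2\sigma}\le C\Big(\int u^p\eta^q\Big)^{1/p}\le C\Big(\int f\eta^q\Big)^{1/p},
\]
which gives the first bound. Hence $h=u-G*(\one_{B_{5/2}}f)$ is polyharmonic in $B_{5/2}$ and bounded in $L^1(B_{5/2})$, so $|\Delta h|\le C$ in $B_2$. Since $\Delta G\le0$, the second bound follows.
\end{proof}

\begin{lemma}\label{riesz}
Let $w\in L^1_{loc}(\R^n)$ be nonnegative and superharmonic, and let $(-\Delta)^\sigma w=\mu$ be a nonnegative measure. Then $w=G*\mu+b$ for a constant $b\ge0$.
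\end{lemma}

\begin{proof}
The averages of $w$ over $B_R$ are bounded for $R\ge1$. Take $0\le\varphi\in C_c^\infty(B_1)$, $\varphi\not\equiv0$, and a cutoff $\eta_R$ equal to $1$ on $B_R$ and supported in $B_{2R}$. Then
\[
(-\Delta)^\sigma(\eta_R\,G*\varphi)=\varphi+O(R^{-n})\one_{B_{2R}} .
\]
Testing the equation with $\eta_R\,G*\varphi$ and letting $R\to\infty$ gives $\int(1+|y|)^{-s}\,\ud\mu<\infty$. The average of $G(\cdot-y)$ over $B_R$ is at most $C(R+|y|)^{-s}$, so the averages of $G*\mu$ over $B_R$ tend to $0$. Thus $w-G*\mu$ is polyharmonic and the averages of its absolute value are bounded. By the scaled form of \eqref{interior} it is a constant. This constant is the limit of the averages of $w$, so it is nonnegative.
\end{proof}

The next identity is a version of the Pohozaev identity of \cite{JLX,NTZ} with a smooth cutoff.

\begin{lemma}\label{poho}
Let $\chi\in C_c^\infty(\R^n)$, let $u>0$ and $a$ be $C^1$ near $\operatorname{supp}\chi$, and put $H=u-G*(\chi f)$. Then
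\[
\int\chi f\,(\nu H+x\cdot\nabla H)+\int\chi\Big(\sigma a+\frac12x\cdot\nabla a\Big)u^2=-\int(x\cdot\nabla\chi)\Big(\frac{u^{p+1}}{p+1}+\frac{au^2}{2}\Big).
\]
\end{lemma}

\begin{proof}
Put $g=\chi f$. Symmetrizing the double integral and using $x\cdot\nabla G=-2\nu G$, we get $\int g\,(\nu+x\cdot\nabla)(G*g)=0$. So the first integral equals $\int\chi f(\nu u+x\cdot\nabla u)$. Now integrate by parts, using $n/(p+1)=\nu$ and $n/2-\nu=\sigma$.
\end{proof}

\begin{lemma}\label{mass}
Let $D\subset B_3$ be open, and let $u\in C(\overline D)$ be a nonnegative solution of \eqref{eq} in $D$ with $0\le a\le A$. Suppose that $\dist(x,\partial D)^\nu u(x)$ attains its maximum at $x_0$, and that this maximum is at least $1$. Then $\int_Du^p\ge c/u(x_0)$, where $c=c(n,\sigma,A)>0$.
\end{lemma}

\begin{proof}
Let $\ell=u(x_0)^{-1/\nu}\le\dist(x_0,\partial D)$. The function $v(y)=u(x_0+\ell y)/u(x_0)$ satisfies $v\le2^\nu$ and $|(-\Delta)^\sigma v|\le Cv$ in $B_{1/2}$. By \eqref{interior}, $1=v(0)\le C\|v\|_{L^p(B_{1/2})}$. Since $u(x_0)^p\ell^n=1/u(x_0)$, the lemma follows.
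\end{proof}

\section{Analysis of blow up points}

In this section the potentials are either all zero, or all satisfy $(\mathrm A_k)$ with the same $k$ and $A$.

\begin{lemma}\label{positive}
Assume $(\mathrm A_k)$. There are $\eps\in(0,\frac12]$ and $t_0,c>0$, depending only on $n,\sigma,A$, with the following property. Let $\xi\in B_2$, let $\omega\ge0$ be a bounded radial function supported in $B_{t_0}$, and let $|v-1|\le\eps$. Then
\[
\int\Big(\sigma a(\xi+x)+\frac12x\cdot\nabla a(\xi+x)\Big)\omega v^2\,\ud x\ge c\int|x|^k\omega\,\ud x .
\]
\end{lemma}

\begin{proof}
Denote the expression in parentheses by $\mathcal P(x)$. If $a(\xi)\ge1/A$, then $\mathcal P\ge1/A$ in $B_{t_0}$ for small $t_0$, and we are done. Otherwise $k=2$ and $\Delta a(\xi)\ge1/A$. Since $a\ge0$, we have $|\nabla a(\xi)|^2\le Ca(\xi)$, and so $|\mathcal P(x)|\le C(a(\xi)+|x|^2)$. The mean of $\mathcal P$ over $\partial B_r$ is
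\[
\sigma a(\xi)+\frac{\sigma+1}{2n}\Delta a(\xi)r^2+O(r^3)\ge c'(a(\xi)+r^2)\qquad\text{for }r\le t_0 .
\]
Thus the integral is at least $(c'-C\eps)\int(a(\xi)+|x|^2)\omega$, and we take $\eps$ small.
\end{proof}

We fix this $\eps$, and take $\eps=\frac12$ when the potentials vanish. The following proposition is the main step.

\begin{proposition}\label{key}
Let $u_i\ge0$ solve \eqref{eq} with potentials $a_i$ in balls $B_{d_i}(x_i)\subset B_2$. Suppose that $m_i=u_i(x_i)\to\infty$, and that
\[
u_i\le C_0m_i,\qquad\Delta u_i\le\Lambda_i\qquad\text{in }B_{d_i}(x_i),
\]
where $\Lambda_i\ge0$. Let $r_i>0$ satisfy
\begin{equation}\label{radii}
r_i/d_i\to0,\qquad m_ir_i^\nu\to\infty,\qquad\Lambda_im_ir_i^{s+2}\to0 .
\end{equation}
Then, along a subsequence, there are $\xi_i=x_i+o(r_i)$ and $\lambda_i>0$ such that $m_i\lambda_i^\nu$ is a positive constant and
\begin{equation}\label{close}
\Big|\frac{u_i(\xi_i+x)}{U_{\lambda_i}(x)}-1\Big|\le\eps\qquad\text{for }|x|\le r_i .
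\end{equation}
Under $(\mathrm A_k)$ we also have
\begin{equation}\label{vanish}
\Big(\frac{r_i}{\lambda_i}\Big)^s\int_{B_{r_i/4}}|x|^kU_{\lambda_i}^2\to0 .
\end{equation}
\end{proposition}

\begin{proof}
We pass to subsequences freely. Note that $r_i\to0$.

{\bf Step 1.} Let $\ell_i=m_i^{-1/\nu}=o(r_i)$. The functions $m_i^{-1}u_i(x_i+\ell_iy)$ are bounded on balls exhausting $\R^n$, and their Laplacians are at most $\Lambda_im_i\ell_i^{s+2}\to0$. By \eqref{interior} they converge in $C^2_{loc}$ to a nonnegative superharmonic solution of \eqref{model} which equals $1$ at the origin. The limit is therefore positive, and equals some $U_\lambda(\cdot-\xi)$. Put $\lambda_i=\lambda\ell_i$ and $\xi_i=x_i+\ell_i\xi$, and move the origin to $\xi_i$. Then $\lambda_i^\nu u_i(\lambda_i\,\cdot)\to U$ locally uniformly.

Let $t_i$ be the largest $t\le r_i$ such that $|u_i/U_{\lambda_i}-1|\le\eps$ on $\overline B_t$. Then $R_i=t_i/\lambda_i\to\infty$.

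{\bf Step 2.} Define $w_i(z)=t_i^s\lambda_i^{-\nu}u_i(t_iz)$. On balls exhausting $\R^n$,
\[
(-\Delta)^\sigma w_i=F_i:=t_i^{2\sigma}a_i(t_iz)w_i+R_i^{-2\sigma}w_i^p,\qquad\Delta w_i\le\Lambda_it_i^{s+2}\lambda_i^{-\nu}\to0 .
\]
Moreover $w_i\le2\kappa|z|^{-s}$ in $B_1$. By the mean value inequality, $w_i$ is bounded in $L^1_{loc}(\R^n)$. Since $\Delta w_i$ is bounded above, $w_i\to w$ in $L^1_{loc}$ for a nonnegative superharmonic $w$, and $F_i$ converges weakly to the measure $\mu=(-\Delta)^\sigma w\ge0$.

In the variable $y=R_iz$, the measure $R_i^{-2\sigma}w_i^p\,\ud z$ becomes $(\lambda_i^\nu u_i(\lambda_iy))^p\,\ud y$, and $\lambda_i^\nu u_i(\lambda_iy)\le2U(y)$ for $|y|\le R_i$. The first term of $F_i$ tends to zero in $L^1(B_1)$. By dominated convergence, $\mu=m_0\delta_0$ in $B_1$. Lemma \ref{riesz} now gives
\begin{equation}\label{limit}
w=m_0G+H,\qquad H=G*\mu'+b,
\end{equation}
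where $b\ge0$, and $\mu'=\mu-m_0\delta_0\ge0$ vanishes in $B_1$.

{\bf Step 3.} Let $\chi\in C_c^\infty(B_{1/2})$ be radial, with $0\le\chi\le1$ and $\chi=1$ on $B_{1/4}$. Put $H_i=w_i-G*(\chi F_i)$. Then $H_i\to H$ in $L^1(B_1)$, and $(-\Delta)^\sigma H_i=(1-\chi)F_i\to0$ uniformly in $B_1$. By \eqref{interior}, $H_i\to H$ in $C^1(\overline B_{1/2})$.

Apply Lemma \ref{poho} to $u_i$ with the cutoff $\chi(\cdot/t_i)$, and multiply by $R_i^s$. Since $u_i\le C\lambda_i^\nu t_i^{-s}$ where the cutoff is not locally constant, we get
\[
\int\chi F_i(\nu H_i+z\cdot\nabla H_i)+I_i=O(R_i^{-2\sigma}+t_i^{2\sigma}),
\]
where
\[
I_i=R_i^s\int\chi(x/t_i)\Big(\sigma a_i+\frac12x\cdot\nabla a_i\Big)u_i^2\,\ud x .
\]
The first integral tends to $\nu m_0H(0)\ge0$. If $a_i\equiv0$, then $I_i=0$. Under $(\mathrm A_k)$, Lemma \ref{positive} with $\omega=\chi(\cdot/t_i)U_{\lambda_i}^2$ gives
\begin{equation}\label{Ii}
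I_i\ge cR_i^s\int_{B_{t_i/4}}|x|^kU_{\lambda_i}^2\ge0 .
\end{equation}
In both cases $I_i\to0$ and $H(0)=0$. By \eqref{limit}, $\mu'=0$ and $b=0$. Hence $w=\kappa|z|^{-s}$.

{\bf Step 4.} Let $D_i=\{t_i/2<|x|<2t_i\}$. Since $\mu'=0$,
\[
\int_{D_i}u_i^p\le\lambda_i^\nu\int_{\{1/2<|z|<2\}}F_i=o(1/m_i).
\]
As $u_i\le C_0m_i$ in $D_i$, Lemma \ref{mass} shows that $\dist(x,\partial D_i)^\nu u_i(x)<1$ in $D_i$ for large $i$. Therefore
\[
F_i=t_i^{2\sigma}(a_i+u_i^{p-1})(t_iz)\,w_i\le Cw_i\qquad\text{for }3/4<|z|<3/2 .
\]
By \eqref{interior}, $w_i\to\kappa$ uniformly on $\partial B_1$. In other words, $u_i/U_{\lambda_i}\to1$ uniformly on $\partial B_{t_i}$. The maximality of $t_i$ forces $t_i=r_i$ for large $i$. This proves \eqref{close}, and \eqref{vanish} follows from \eqref{Ii}.
\end{proof}

The next estimate contains both \eqref{harnack} and Schoen's inequality.

\begin{proposition}\label{general}
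Let $u\ge0$, $u\not\equiv0$ in $B_{3/2}$, solve \eqref{eq}. Let $\Delta u\le\Lambda$ in $B_2$, where $\Lambda\ge0$, and put $M=\sup_{B_{3/2}}u$. Then
\[
\inf_{B_2}u\le C\max\big\{M^{-1},\ \Lambda^{\frac{s}{s+2}}M^{-\frac{2}{s+2}}\big\},
\]
where $C$ depends only on $n,\sigma$, and on $A$ in case $(\mathrm A_k)$.
\end{proposition}

\begin{proof}
Otherwise there are solutions $u_i$ and numbers $K_i\to\infty$ with
\[
e_i:=\inf_{B_2}u_i=K_i\max\big\{M_i^{-1},\ \Lambda_i^{\frac{s}{s+2}}M_i^{-\frac{2}{s+2}}\big\}.
\]
By Lemma \ref{universal}, $e_i\le C$, so $M_i\to\infty$. Let $x_i$ maximize $(2-|x|)^su_i(x)$ on $\overline B_2$, and put $d_i=(2-|x_i|)/2\le1$ and $m_i=u_i(x_i)$. Then $u_i\le2^sm_i$ in $B_{d_i}(x_i)$, and $m_i\ge d_i^sm_i\ge4^{-s}M_i$.

Define $r_i$ by $m_ir_i^se_i=K_i^{1/2}$. Then
\[
\frac{r_i^s}{d_i^s}\le4^sK_i^{-1/2},\qquad(m_ir_i^\nu)^2=\frac{K_i^{1/2}m_i}{e_i},\qquad\Lambda_im_ir_i^{s+2}\le\Big(\frac{M_i}{m_i}\Big)^{2/s}K_i^{-\frac{s+2}{2s}},
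\]
so \eqref{radii} holds. Evaluating \eqref{close} at $|x|=r_i$ gives $e_i\le C/(m_ir_i^s)=Ce_iK_i^{-1/2}$, a contradiction.
\end{proof}

The critical dimensions come from the exponent
\begin{equation}\label{theta}
\theta_k=2\sigma+k-\frac s2-\frac{s}{s+2}.
\end{equation}
If $n\ge6\sigma+2k-1$, then $s>2$ and $\theta_k\le\frac12-\frac s{s+2}<0$. If $n\le6\sigma+2k-2$, then $\theta_k\ge1-\frac s{s+2}>0$.

\begin{proposition}\label{pointwise}
Assume $(\mathrm A_k)$ and $n\ge6\sigma+2k-1$. If $u\ge0$ solves \eqref{eq} in $B_r(x_0)\subset B_2$, and $\Delta u\le\Lambda$ there, then $u(x_0)\le C(n,\sigma,A,\Lambda)\,r^{-s-2}$.
\end{proposition}

\begin{proof}
Suppose that the estimate fails along a sequence. Maximizing $(r/2-|x-x_0|)^{s+2}u(x)$ on $\overline B_{r/2}(x_0)$, we find $x_i$ and $d_i\le1$ such that, with $m_i=u_i(x_i)$,
\[
m_id_i^{s+2}\to\infty,\qquad u_i\le2^{s+2}m_i\quad\text{in }B_{d_i}(x_i).
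\]
The radii $r_i=m_i^{-1/(s+2)}/\log m_i$ satisfy \eqref{radii}. Restricting the integral to $B_{\lambda_i}$, we see that the left side of \eqref{vanish} is at least
\[
c\,r_i^s\lambda_i^{2\sigma+k-s}\ge c\,\lambda_i^{\theta_k}|\log\lambda_i|^{-s}.
\]
This tends to infinity because $\theta_k<0$, which contradicts \eqref{vanish}.
\end{proof}

\section{Construction of blow up solutions}

Write $V_\lambda=pU_\lambda^{p-1}$, $V=V_1$ and $\Pi\varphi=\varphi-\varphi(0)$. A function is called even if $\varphi(-x)=\varphi(x)$.

We use the non-degeneracy of $U$: every bounded solution of $\phi=G*(V\phi)$ is a linear combination of $Z=\nu U+y\cdot\nabla U$ and $\partial_1U,\dots,\partial_nU$. For solutions of finite energy this is proved in \cite{BWW}. Since $V=O(|y|^{-4\sigma})$, iterating the equation shows that a bounded solution is $O(|y|^{-s})$, and so it has finite energy.

\begin{lemma}\label{fixed}
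There are $R_0,\eps_0>0$ with the following property. Let $\rho\ge R_0\lambda$, let $Q=-Q$ be a compact set containing $B_\rho$, and let $\omega\in C(Q)$ be positive with $\sup_{B_\rho}\omega\le2\inf_Q\omega$. Put
\[
\mathcal C=\{\psi\in C(Q):\psi\text{ is even},\ |\psi|\le\omega\}.
\]
If $E:\mathcal C\to\eps_0\mathcal C$ is continuous and has relatively compact range, then some $\psi\in\mathcal C$ solves
\begin{equation}\label{fp}
\psi=\Pi\,G*(\one_{B_\rho}V_\lambda\psi)+E(\psi)\quad\text{in }Q .
\end{equation}
\end{lemma}

\begin{proof}
By scaling we may take $\lambda=1$. The operator $K\psi=\Pi\,G*(V\psi)$ is compact on the even functions in $L^\infty(\R^n)$, because the functions $G*(V\psi)$ with $|\psi|\le1$ are equicontinuous and decay uniformly.

Suppose $\psi=K\psi$. Then $\psi(0)=0$ and $\psi=G*(V\psi)+b$ for a constant $b$. Multiplying by $VZ$ and using $Z=G*(VZ)$, we get $b\int VZ=0$. But $\int VZ=-\partial_\lambda\int U_\lambda^p\big|_{\lambda=1}=-\nu m_0$, so $b=0$. Being even, $\psi$ is a multiple of $Z$, and $\psi(0)=0$ gives $\psi=0$. Thus $I-K$ is invertible.

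Since $\|K-K\one_{B_\rho}\|\to0$ as $\rho\to\infty$, the operators $I-K\one_{B_\rho}$ have uniformly bounded inverses for $\rho\ge R_0$. For even $e\in C(Q)$ put
\[
Se=e+K\one_{B_\rho}(I-K\one_{B_\rho})^{-1}(\one_{B_\rho}e).
\]
Then $Se=K(\one_{B_\rho}Se)+e$ in $Q$, and $|Se-e|\le C_*\sup_{B_\rho}|e|$. With $\eps_0=1/(1+2C_*)$, Schauder's theorem applies to $S\circ E:\mathcal C\to\mathcal C$.
\end{proof}

\begin{lemma}\label{core}
Let $\rho\to0$ and $\lambda/\rho\to0$ in such a way that $c\rho^2\le U_\lambda\le C$ on $\partial B_\rho$. Let $u=U_\lambda+\varphi+\psi>0$ in $B_\rho$, where $|\varphi|\le C|x|^2$ and $|\psi|\le C\rho^2$. Put
\[
N=\one_{B_\rho}(u^p-V_\lambda\psi)-U_\lambda^p .
\]
Then $\|G*N\|_{L^\infty}=o(\rho^2)$ and $\int_{B_\rho}u^p=(1+o(1))m_0\lambda^\nu$, uniformly in $\varphi$ and $\psi$.
\end{lemma}

\begin{proof}
In $B_\rho$ we have $|\varphi+\psi|/U_\lambda\le C((\lambda+|x|)/\rho)^s$. The second assertion follows by dominated convergence.

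For $-1\le t\le C$ we have $|(1+t)^p-1-pt|\le C|t|^{1+\min\{1,p-1\}}$, and $s\min\{1,p-1\}\ge1$. Hence
\[
|N|\le C\rho\,(\lambda+|x|)V_\lambda\qquad\text{in }B_\rho,
\]
and the potential of the right side is $O(\rho\lambda)$. Outside $B_\rho$ we have $|N|\le C(\rho/|x|)^{n+2\sigma}$, which contributes $O(\rho^{2\sigma})$.
\end{proof}

We first glue one bubble to $|x|^2$, which is annihilated by $(-\Delta)^\sigma$ because $\sigma\ge2$.

\begin{proposition}\label{one}
Let $a\equiv0$, or let $a=|x|^k$ with $k\in\{0,2\}$ and $n\le6\sigma+2k-2$. There is $\delta>0$ such that, for all small $\lambda$, the equation \eqref{eq} has a solution in $B_\delta$ with
\[
\tfrac12(U_\lambda+|x|^2)\le u\le\tfrac32(U_\lambda+|x|^2).
\]
\end{proposition}

\begin{proof}
Let $0<\delta<1$, $Q=\overline B_\delta$ and $w=U_\lambda+|x|^2$. Define $\rho$ by $\rho^{s+2}=\lambda^\nu$, so that $U_\lambda$ is comparable to $\rho^2=\lambda^{s/(s+2)}$ on $\partial B_\rho$. Choose $c_1=c_1(n,\sigma)>0$ such that $\omega=c_1(\rho^2+|x|^2)\le w/2$.

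For $\psi\in\mathcal C$ put $u=w+\psi$, let $N$ be as in Lemma \ref{core}, and define
\[
g=\one_{Q\setminus B_\rho}u^p+\one_Q\,a\,(u-U_\lambda),\qquad E(\psi)=\Pi\,G*(N+\one_QaU_\lambda+g).
\]
If $\psi$ solves \eqref{fp}, then $u=G*(\one_Qf)+|x|^2+\text{const}$ in $Q$, so $u$ is the required solution.

The function $g$ is even and $|g|\le C$. Hence $\nabla(G*g)(0)=0$ and $|\nabla^2G*g|\le C\delta^{2\sigma-2}$, so that $|\Pi\,G*g|\le C\delta^2|x|^2$. For $a=|x|^k$ we have $aU_\lambda\le C\lambda^\nu(\lambda+|x|)^{k-s}$, and therefore
\[
\|G*(\one_QaU_\lambda)\|_{L^\infty}\le C(\lambda^\nu+\lambda^{2\sigma+k-\nu})|\log\lambda|=o(\rho^2),
\]
because $\nu>s/(s+2)$ and $\theta_k>0$. Together with Lemma \ref{core}, this gives $|E(\psi)|\le(C\delta^2+o(1))\omega$. The map $E$ is continuous and its range is bounded in $C^1(Q)$ for fixed $\lambda$. We fix $\delta$ small and apply Lemma \ref{fixed}.
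\end{proof}

Next we place bubbles on a lattice. Write $x=(x',x'')\in\R^4\times\R^{n-4}$, identify $\Z^4$ with $\Z^4\times\{0\}$, and put $\gamma=2+1/s\in(2,3]$. We need a \emph{positive} periodic Green function whose regular part vanishes at the poles. This is where the number $4$ enters.

\begin{lemma}\label{green}
There is an even, $\Z^4$-periodic function $W\ge c>0$ with $(-\Delta)^\sigma W=\sum_{z\in\Z^4}\delta_z$ in $\R^n$, such that $W-G=O(|x|^2)$ near $0$ and
\begin{equation}\label{growth}
|W-G|+|\nabla(W-G)|\le C(1+|x''|)^\gamma\qquad\text{for }x'\in[-\tfrac23,\tfrac23]^4 .
\end{equation}
\end{lemma}

\begin{proof}
Let $\vartheta(t,\xi)=\sum_{j\in\Z}e^{-t(\xi-j)^2}$, and put
\[
\vartheta_2=\vartheta(t,\tfrac12),\qquad\vartheta_3=\vartheta(t,0),\qquad\vartheta_4=\sum_{j\in\Z}(-1)^je^{-tj^2}.
\]
Jacobi's product formulas give $\vartheta(t,\xi)\ge\vartheta_2$ and $0<\vartheta_4<1$, and Jacobi's identity states that $\vartheta_3^4=\vartheta_2^4+\vartheta_4^4$; see \cite[Chapter 21]{WW}. With $r=|x''|$, define
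\[
\mathcal B(t,x)=\sum_{z\in\Z^4}e^{-t|x-z|^2}+1-\vartheta_3^4+\vartheta_2^4\,tr^2,\qquad W(x)=\frac{c_G}{\Gamma(\nu)}\int_0^\infty\mathcal B(t,x)\,t^{\nu-1}\,\ud t .
\]
The term $e^{-t|x|^2}$ alone would give $G$. The sum over $z$ equals $e^{-tr^2}\prod_{l=1}^4\vartheta(t,x_l)$, so
\[
\mathcal B\ge\vartheta_2^4(e^{-tr^2}+tr^2)+1-\vartheta_3^4\ge1-\vartheta_4^4>0 .
\]
Thus $W\ge c>0$.

Let $x'\in[-\frac34,\frac34]^4$. For $t\ge1$ we have $|\mathcal B-e^{-t|x|^2}|\le C(1+r^2)e^{-t/16}$. For $t\le1$, Poisson summation gives
\[
\mathcal B=\pi^2t^{-2}(e^{-tr^2}-1+tr^2)+O(1+r^2).
\]
Since $s+\gamma\ge4$ and $2<\gamma<4$, the first term contributes at most
\[
C\int_0^\infty t^{-1-\gamma/2}\min\{tr^2,t^2r^4\}\,\ud t=Cr^\gamma .
\]
So the integral defining $W$ converges off the lattice, and $|W-G|\le C(1+r)^\gamma$ for these $x'$.

To compute $(-\Delta)^\sigma W$, restrict the integral to $t>\tau$. The result is $\sum_zG_\tau(x-z)$ plus a polynomial of degree at most two, where $G_\tau(x)=\frac{c_G}{\Gamma(\nu)}\int_\tau^\infty e^{-t|x|^2}t^{\nu-1}\ud t$. The function $G-G_1$ is smooth and $G_1$ decays rapidly. By scaling,
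\[
(-\Delta)^\sigma G_\tau=\delta_0+\tau^{n/2}\phi(\sqrt\tau\,x)
\]
for a fixed Schwartz function $\phi$. The lattice sum of the last term is $O(\tau^{(n-4)/2})$, which tends to $0$ with $\tau$ since $n\ge5$. Hence $(-\Delta)^\sigma W=\sum_z\delta_z$.

The gradient bound in \eqref{growth} now follows from \eqref{interior}. Finally, $W-G$ is smooth near $0$ and even, and it vanishes at $0$ because $\mathcal B(t,0)=1$.
\end{proof}

\begin{proposition}\label{lattice}
For $d>0$ put $\rho=d^{\gamma/2}$ and $q=d^{s+\gamma}$, and define $\lambda$ by $m_0\lambda^\nu=q$. There is $\delta>0$ such that, for all small $d$, the equation \eqref{model} has a positive $d\Z^4$-periodic solution $u$ in $\{|x''|<\delta\}$ with the following properties:
\[
u\ge cU_\lambda\ \text{ in }B_\rho,\qquad\int_{B_\rho}u^p=(1+o(1))q,\qquad u\le C\ \text{ outside }\bigcup_{z\in\Z^4}B_\rho(dz).
\]
\end{proposition}

\begin{proof}
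{\bf Step 1.} Let $0<\delta<1$ and $Q=[-\frac d2,\frac d2]^4\times\{|x''|\le\delta\}$. Note that $\rho=o(d)$ and $\lambda=O(d^2)=o(\rho)$. On $\partial B_\rho$, $U_\lambda$ is comparable to $d^{\gamma-1/2}$, which lies between $\rho^2$ and $1$.

Let $W_d=d^{-s}W(\cdot/d)$ and $H_d=W_d-G$. By Lemma \ref{green}, $|qH_d|\le C|x|^2$ in $B_\rho$. In the $\rho$-neighborhood of $Q$,
\begin{equation}\label{Hd}
q|H_d|+qd|\nabla H_d|\le C(d+|x''|)^\gamma\le C(\rho^2+|x''|^2).
\end{equation}
Define $w=U_\lambda+qH_d+|x''|^2$ on $Q$. Outside $B_\rho$ we have $|U_\lambda-qG|\le Cd^{\gamma-1/2}(\lambda/\rho)^2=o(\rho^2)$. Hence, in $Q\setminus B_\rho$,
\[
w=d^\gamma W(x/d)+|x''|^2+o(\rho^2)\ge c\rho^2+|x''|^2,\qquad w\le C .
\]
In $B_\rho$ we have $w=(1+o(1))U_\lambda$. So we can choose $c_1=c_1(n,\sigma)>0$ with $\omega=c_1(\rho^2+|x''|^2)\le w/2$ in $Q$.

{\bf Step 2.} Let $g$ be bounded, even, $d\Z^4$-periodic and supported in $\{|x''|\le\delta\}$. Let $\bar g(x'')$ be its mean in $x'$, and let $\Phi$ be a radial fundamental solution of $(-\Delta)^\sigma$ in $\R^{n-4}$. Put
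\[
Tg=\Phi*\bar g+\frac1{(\sigma-1)!}\int_0^\infty\tau^{\sigma-1}e^{\tau\Delta}(g-\bar g)\,\ud\tau .
\]
The decay of the heat semigroup on the torus gives $\|e^{\tau\Delta}(g-\bar g)\|_\infty\le Ce^{-c\tau/d^2}\|g\|_\infty$. Thus $Tg$ is even and periodic, $(-\Delta)^\sigma Tg=g$, and the integral term is $O(d^{2\sigma}\|g\|_\infty)$. The term $\Phi*\bar g$ is an even function of $x''$, and $\nabla^2\Phi$ is locally integrable. Therefore
\begin{equation}\label{Tg}
|\Pi\,Tg|\le\big(\beta(\delta)|x''|^2+Cd^4\big)\|g\|_\infty\quad\text{in }Q,
\end{equation}
where $\beta(\delta)\to0$ as $\delta\to0$.

{\bf Step 3.} For $\psi\in\mathcal C$ put $u=w+\psi$ and $f_0=\one_{B_\rho}u^p$. Let $g$ be the periodic extension of $\one_{Q\setminus B_\rho}u^p$, so that $0\le g\le C$. With $N$ as in Lemma \ref{core}, define
\[
E(\psi)=\Pi\big[G*N+(H_d*f_0-qH_d)+Tg\big].
\]
By Lemma \ref{core}, $G*N=o(\rho^2)$ and $\int f_0=(1+o(1))q$. Then \eqref{Hd} and $\rho=o(d)$ give $H_d*f_0-qH_d=o(\omega)$. By \eqref{Tg} and $d^4=o(\rho^2)$, we conclude that $|E(\psi)|\le(C\beta(\delta)+o(1))\omega$. The map $E$ is continuous, and its range is bounded in $C^1(Q)$ for fixed $d$.

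Fix $\delta$ small. Lemma \ref{fixed} gives a solution of \eqref{fp}, and for it
\[
u=W_d*f_0+Tg+|x''|^2+\text{const}\quad\text{in }Q .
\]
The right side is periodic, and applying $(-\Delta)^\sigma$ to it yields the periodic extension of $\one_Qu^p$. So it defines a solution of \eqref{model} in $\{|x''|<\delta\}$. The stated properties follow from $w/2\le u\le3w/2$ and Lemma \ref{core}.
\end{proof}

\section{Proof of the main theorems}

We shall use one more estimate. If $u\ge0$ solves \eqref{eq} and $\Delta u\le0$ in $B_3$, then testing the equation with a cutoff and applying the weak Harnack inequality for superharmonic functions gives
\begin{equation}\label{weak}
\int_{B_{3/2}}f\le C\int_{B_2}u\le C\inf_{B_2}u .
\end{equation}

\begin{proof}[\bf Proof of Theorem \ref{T1}]
Let $M=\sup_{B_{3/2}}u$. If $M\le1$, all the inequalities are trivial, so let $M>1$. By Lemma \ref{universal}, Proposition \ref{general} applies with $\Lambda=C(n,\sigma)$. It gives $\inf_{B_2}u\le CM^{-2/(s+2)}$, which implies \eqref{harnack}.

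If $\Delta u\le0$, we take $\Lambda=0$ and get $M\inf_{B_2}u\le C$. Then \eqref{weak} gives $\int_{B_1}u^{p+1}\le M\int_{B_1}f\le C$.

For optimality, take the solutions of Proposition \ref{one} with $a\equiv0$, and replace them by $(\delta/3)^\nu u(\delta x/3)$. Then $\sup_{B_1}u$ is comparable to $\lambda^{-\nu}=\rho^{-s-2}$, and $\inf_{B_2}u$ is comparable to $\rho^2$. Let $\lambda\to0$.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{T2}]
It is enough to bound $u$ in $B_1$. Indeed, by translation and a fixed dilation, which only change $A$, we then obtain a bound in $B_{3/2}$, and Schauder estimates give the bound in $C^{2\sigma}(B_1)$.

In case (i), the bound follows from Lemma \ref{universal} and Proposition \ref{pointwise}.

In case (ii), suppose that $\sup_{B_1}u_i\to\infty$. Let $x_i$ maximize $(\frac54-|x|)^\nu u_i(x)$ on $\overline B_{5/4}$, so that $m_i=u_i(x_i)\to\infty$. By Lemma \ref{mass} and \eqref{weak}, $\inf_{B_2}u_i\ge c/m_i$. Proposition \ref{general} with $\Lambda=0$ then gives $\sup_{B_{3/2}}u_i\le Cm_i$. So Proposition \ref{key} applies with $d_i=\frac14$, $\Lambda_i=0$ and $r_i=1/\log\log m_i$. Since $2\sigma+k-s\le0$, the left side of \eqref{vanish} is at least
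\[
c\,r_i^s\int_{\lambda_i}^{r_i/4}t^{2\sigma+k-s-1}\,\ud t\ge c\,r_i^s\log\frac{r_i}{4\lambda_i}\to\infty ,
\]
a contradiction.

Finally, let $n\le6\sigma+2k-2$. The solutions of Proposition \ref{one} with $a=|x|^k$, dilated as in the preceding proof, solve \eqref{eq} with the potential $(\delta/3)^{2\sigma+k}|x|^k$. They blow up at $0$ as $\lambda\to0$.
\end{proof}

\begin{proof}[\bf Proof of Corollary \ref{C3}]
We combine Proposition \ref{pointwise} with a dichotomy from \cite[Section 2]{JX}. Let $\eta\in C_c^\infty(B_3)$, $0\le\eta\le1$, vanish in $B_r$ and equal $1$ on $B_2\setminus B_{2r}$, with the natural bounds on its derivatives. Testing with a large power $\eta^q$, we get
\[
\int f\eta^q\le C+Cr^{\,n-n/p-2\sigma}\Big(\int u^p\eta^q\Big)^{1/p},
\]
with $C$ independent of $r$. Here $n-n/p-2\sigma>0$. Hence $f\in L^1(B_2)$ and $r^{-2\sigma}\int_{B_{2r}}u\to0$ as $r\to0$, so the equation holds across $0$ in the sense of distributions. Thus $u=G*(\one_{B_2}f)+h$ with $h$ smooth in $B_2$, and $\Delta u$ is bounded above in $B_1\setminus\{0\}$. Proposition \ref{pointwise} gives $u\le C|x|^{-s-2}$ near $0$.

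If $\int_{B_1}|y|^{-s-2}f=\infty$, then Fatou's lemma shows that $(-\Delta)^ju(x)\to+\infty$ as $x\to0$ for $1\le j\le\sigma-1$. So \eqref{sign} holds near $0$.

Otherwise $\int_{B_1}u^{p+1}\le C\int_{B_1}|y|^{-s-2}f<\infty$, and so $a+u^{p-1}\in L^{n/2\sigma}(B_2)$. By \cite[Corollary 1.1]{Li04}, if $0\le u\in L^r(B_2)$ for some $r>n/s$, and $u\le G*(\one_{B_2}\mathcal Vu)+C$ near $0$ with $0\le\mathcal V\in L^{n/2\sigma}(B_2)$, then $u\in L^q$ near $0$ for every finite $q$. It follows that $u$ is bounded near $0$, and the singularity is removable.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{T4}]
By Lemma \ref{universal}, on each compact subset of $\Omega$ the functions $u_i$ and $u_i^p$ are bounded in $L^1$, and $\Delta u_i\le C$. Hence a subsequence converges in $L^1_{loc}$ and almost everywhere to some $u\ge0$, and locally $u-C|x|^2$ is superharmonic. We take the representative of $u$ given at each point by the limit of its averages over small balls; it is lower semicontinuous. By Fatou's lemma, $u_i^p$ converges weakly to $u^p+\mu$ for a measure $\mu\ge0$, and $(-\Delta)^\sigma u=u^p+\mu$.

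Let $u(x_0)>0$. For small $r$ and $x\in B_r(x_0)$, the mean value inequality gives
\[
u_i(x)\ge\frac1{|B_{2r}|}\int_{B_{2r}(x)}u_i-Cr^2\ge\frac{2^{-n}}{|B_r|}\int_{B_r(x_0)}u_i-Cr^2 .
\]
If we fix $r$ small enough, the right side has a positive limit as $i\to\infty$. By \eqref{harnack}, rescaled to $B_r(x_0)$, the $u_i$ are uniformly bounded in $B_{r/3}(x_0)$. Hence $u_i\to u$ in $C^{2\sigma}$ near $x_0$, and $\mu$ vanishes there.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{T5}]
Take the solutions of Proposition \ref{lattice} with $d=d_i\to0$. They are uniformly bounded away from $P$, and they tend to infinity at the points of $d_i\Z^4$. So the set of blow up points is $P$. Each ball $B_\rho(d_iz)$ contributes at least a fixed positive amount to $\int u_i^{p+1}$, so this integral tends to infinity on every ball centered on $P$.

Pass to a subsequence as in Theorem \ref{T4}. Outside the balls $B_\rho(d_iz)$ the functions $u_i^p$ are bounded, so this part of $u_i^p$ converges to $u^p$ in $L^1_{loc}$. Each ball carries the mass $(1+o(1))d_i^{s+\gamma}$. If $n=2\sigma+1$, then $s+\gamma=4$, and $d_i^4$ is the volume of a cell of the lattice. Hence $\mu$ is the four-dimensional Hausdorff measure on $P$. The dilation $u\mapsto(\delta/3)^\nu u(\delta x/3)$ gives solutions in $B_3$, and multiplies $\mu$ by a positive constant.
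\end{proof}

\end{document}
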